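# Stochastic homogenisation of the dynamical Φ⁴₃ model with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the dynamical $\Phi^4_3$ model on the torus, globally in time, for every bounded measurable uniformly elliptic operator in divergence form. The coefficients may be non-symmetric and time-dependent. The ultraviolet limit is uniform over this whole class, and the solution and its flux are continuous under H-convergence. In particular, the model homogenises in almost every realisation of any stationary ergodic medium of this class, and homogenisation commutes with renormalisation. For static media the convergence is uniform in time, and the invariant measures converge.

## 1. Introduction

### 1.1 Previous results

The dynamical $\Phi^4_3$ model was constructed by Hairer [H], and Mourrat and Weber [MW] proved global bounds. For regular variable coefficients there is a general renormalisation theory; see Broux, Singh and Steele [BSS]. Chen and Yang [CY] assume only heat kernel bounds, but work in the Da Prato–Debussche regime, which excludes $\Phi^4_3$.

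Periodic homogenisation of singular SPDEs was first proved in two dimensions [CX1, HS1, CFX]. The best results for $\Phi^4_3$ are the following.

- Chen and Xu [CX2] treat periodic, symmetric, time-independent, Hölder continuous coefficients. They obtain convergence of solutions and fluxes from the convergence of stochastic objects, which is deferred to a companion paper.
- Hairer and Singh [HS2] treat regular space-time periodic coefficients, without symmetry and with an oscillating coupling. They also describe the counterterms in detail.

Both works rely on uniform gradient estimates for the heat kernel. These fail for measurable coefficients, and are not uniform in a general random medium. The question of random coefficients is raised in [CX1, §1]. Clozeau and Singh [CS] describe their two-dimensional well-posedness theorem as a "step-0" towards it. I know of no previous homogenisation theorem for $\Phi^4_3$ with random coefficients, and no construction of the model with measurable coefficients. This paper gives both.

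### 1.2 Setting

Fix $\Lambda\ge1$. A *medium* is a pair $\mathbf a=(a,\lambda)$ of measurable functions on $\mathbb R\times\mathbb T^3$, with $a$ matrix-valued, such that
$$e\cdot ae\ge\Lambda^{-1}|e|^2,\qquad e\cdot a^{-1}e\ge\Lambda^{-1}|e|^2\quad(e\in\mathbb R^3),\qquad \Lambda^{-1}\le\lambda\le\Lambda .$$
Put $\mathcal L=\partial_t-\nabla\cdot a\nabla+1$. Let $P_{s,t}$ be its evolution operators and $p(z,\bar z)$ their kernel, where $z=(t,x)$, $\bar z=(s,y)$, and $p=0$ for $t\le s$.

We write $\mathbf a_n\to\mathbf a$ if $\lambda_n\to\lambda$ weak-$*$ and $a_n$ *H-converges* to $a$. The latter means that on every bounded time interval, for all initial data in $L^2$ and sources in $L^2H^{-1}$, the solutions of the linear equation satisfy $u_n\rightharpoonup u$ in $L^2H^1$ and $a_n\nabla u_n\rightharpoonup a\nabla u$ in $L^2$.

Let $\xi$ be space-time white noise and $\chi$ a smooth probability density supported in the unit ball of $\mathbb R^3$. For $0<\delta\le1$, let $\xi_\delta=\chi_\delta*\xi$ be the spatial mollification at scale $\delta$. Define
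$$X_\delta(z)=\int p(z,\bar z)\xi_\delta(\bar z)\,d\bar z,\qquad Q(z,z')=\mathbb E X_\delta(z)X_\delta(z'),$$
$$c_1(z)=Q(z,z),\qquad c_2(z)=\int p(z,\bar z)\lambda(\bar z)Q(z,\bar z)^2\,d\bar z .$$
We study
$$\mathcal L\phi_\delta=-\lambda\phi_\delta^3+\lambda(3c_1-18c_2)\phi_\delta+\xi_\delta,\qquad \phi_\delta(0)=\varphi\in C(\mathbb T^3).\tag{1}$$
For $\lambda=1$ these are the counterterms of [CX2]. For a constant medium they are the usual constants, and (1) is the standard approximation of dynamical $\Phi^4_3$.

Let $Y_\delta$ be defined like $X_\delta$, but integrating only over $s>0$. Define $w_\delta$ by
$$\phi_\delta(t)=P_{0,t}\varphi+Y_\delta(t)+w_\delta(t).$$
Fix $T\in\mathbb N$ and a smooth vector field $\psi$. The tested flux is $J_\delta=\int_0^T\!\int a\nabla\phi_\delta\cdot\psi$.

Fix $\sigma\in(\frac12,0.54]$. Let $\mathcal C^{-\sigma}$ be the closure of the smooth functions in $B^{-\sigma}_{\infty,\infty}$, with norm $\|\cdot\|_{-\sigma}$. An unmarked norm of a function is the supremum norm. Set
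$$[\varphi]=\sup_{0<t\le1}t^{\sigma/2}\|P_{0,t}\varphi\|,$$
$$\mathsf U_\delta=(Y_\delta,w_\delta,J_\delta)\in\mathcal X:=C([0,T];\mathcal C^{-\sigma})\times C([0,T]\times\mathbb T^3)\times\mathbb R .$$

**Convention.** Constants depend only on $\Lambda,\sigma,\chi,T,\psi$ and a bound $N$ on the data. The letter $Z$ denotes a nonnegative random variable, changing from line to line, each of whose moments is bounded by such a constant. The variable may depend on the medium and on $\delta$, but **its moment bounds do not**. The exponent $\theta>0$ depends only on $\Lambda$ and $\sigma$.

### 1.3 Results

**Theorem 1 (uniform renormalisation).** Let $\mathbf a$ be any medium and let $[\varphi]\le N$.

1. As $\delta\to0$, $\mathsf U_\delta$ converges in every $L^q(\Omega;\mathcal X)$, $q<\infty$, uniformly in $\mathbf a$ and $\varphi$. The limit $\mathsf U=(Y,w,J)$ does not depend on $\chi$, and
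$$\|\mathsf U_\delta-\mathsf U\|_{\mathcal X}\le e^Z\delta^\theta .$$
2. We have $\|w_\delta\|\le Z$. If also $[\varphi']\le N$, then $\|w_\delta(\varphi)-w_\delta(\varphi')\|\le e^Z[\varphi-\varphi']^\theta$.
3. For each $t>0$, $\|\phi_\delta(t)-X_\delta(t)\|\le Ct^{-1/2}+Z$, with constants independent of $t$ and $\varphi$.

Parts 2 and 3 also hold for the limit $\phi(t)=P_{0,t}\varphi+Y(t)+w(t)$, which we regard as the case $\delta=0$.

**Theorem 2 (H-continuity).** Let $\mathbf a_n\to\mathbf a$, let $\varphi_n\to\varphi$ uniformly, and let $\delta_n\to0$ at any speed, with $\delta_n=0$ allowed. Then
$$\mathsf U^{\mathbf a_n}_{\delta_n}\longrightarrow\mathsf U^{\mathbf a}\qquad\text{in every }L^q(\Omega;\mathcal X),\ q<\infty.$$
Moreover, for two media with the same $\lambda$ and data with $\|\varphi\|,\|\varphi'\|\le N$,
$$\sup_{t\le T}\|\phi(t)-\phi'(t)\|_{-\sigma}\le e^Z\eta^\theta,$$
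where $\eta$ is the distance between the linear problems:
$$\eta=\sup_z e^{-|t|/2}\|p(z,\cdot)-p'(z,\cdot)\|_{L^1}+\sup_{t\le T}\|P_{0,t}\varphi-P'_{0,t}\varphi'\| .$$

**Corollary 3 (quenched stochastic homogenisation).** Let $(a,\lambda)$ be a stationary ergodic random field on $\mathbb R\times\mathbb R^3$, independent of $\xi$, satisfying the bounds of §1.2. Define a medium on the torus by
$$\mathbf a_\varepsilon(t,x)=(a,\lambda)(t/\varepsilon^2,x/\varepsilon),\qquad x\in[0,1)^3 .$$
Let $\bar a$ be the homogenised matrix of the linear equation. For almost every realisation of the medium, as $(\varepsilon,\delta)\to(0,0)$ in any manner, the solution of (1) and its flux converge in the sense of Theorem 2. The limit is the standard dynamical $\Phi^4_3$ model with matrix $\bar a$ and coupling $\mathbb E\lambda$.

No mixing or continuity is assumed. Static media, such as the random checkerboard, are included.

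**Theorem 4 (long times).** Consider time-independent media.

1. The solution extends continuously to data in $\mathcal C^{-\sigma}$ and is a Feller Markov process. It has a unique invariant measure $\mu_{\mathbf a}$. Uniformly in the medium and in the two data,
$$\mathbb E\|\phi(t;\varphi)-\phi(t;\varphi')\|_{-\sigma}\le Ce^{-ct}\qquad(t\ge1).\tag{2}$$
2. If $\mathbf a_n\to\mathbf a$ and $\varphi_n\to\varphi$ in $\mathcal C^{-\sigma}$, then for each $t_0>0$,
$$\sup_{t\ge t_0}\mathbb E\|\phi^{\mathbf a_n}(t)-\phi^{\mathbf a}(t)\|_{-\sigma}\to0 .$$
Also $\mu_{\mathbf a_n}\to\mu_{\mathbf a}$ in the Wasserstein distance $W_1$ on $\mathcal C^{-\sigma}$.

Thus the equilibrium measure in a static ergodic medium converges almost surely to a homogeneous $\Phi^4_3$ measure.

We do not treat gradient nonlinearities or media correlated with the noise, and we do not optimise $\theta$.

### 1.4 Method

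The existing approaches describe the solution in space to an order greater than one. Here only a small Hölder exponent is available, so we expand in time instead.

We show that the flow of $v=\phi-X$ over a time step $h$, viewed as a map on $C(\mathbb T^3)$, equals its second-order Picard expansion up to an error $O(h^{1.04})$. The terms of this expansion are random polynomials. We estimate their kernels directly, so we never multiply a distribution by a function of limited regularity.

The subtraction of $X$ is due to Da Prato and Debussche [DD]. The time-stepping argument follows Davie's approach to rough differential equations [D]. Operator-valued iterated integrals appear in Gubinelli and Tindel [GTi], and induction with analytic maps on growing balls in Kupiainen [K]. Section 7 uses the order-coupling idea of Butkovsky and Scheutzow [BS]. Synchronisation for constant coefficients is due to Gess and Tsatsoulis [GTs].

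## 2. Linear estimates

Write $|z|=|t|^{1/2}+|x|$, using the distance on the torus. Let $g_\tau$ be the periodised centred Gaussian density with covariance $C_0\tau I$, where $C_0=C_0(\Lambda)$ is large.

We use the following standard consequences of the estimates of Nash and Aronson [N, A]. We have $P_{s,t}1=e^{-\tau}$, where $\tau=t-s$. There is $\alpha=\alpha(\Lambda)\in(0,\frac12]$ such that, for $0\le\gamma\le\alpha$,
$$0\le p(z,\bar z)\lesssim e^{-\tau}g_\tau(x-y)\lesssim|z-\bar z|^{-3},\tag{3}$$
$$|p(z,\bar z)-p(z',\bar z)|\lesssim|z-z'|^\gamma\big(|z-\bar z|^{-3-\gamma}+|z'-\bar z|^{-3-\gamma}\big).\tag{4}$$
The bound (4) also holds in the second variable. For $0<\tau\le1$,
$$|p((t,x),\bar z)-p((t,x'),\bar z)|\lesssim|x-x'|^\gamma\tau^{-\gamma/2}\big(g_\tau(x-y)+g_\tau(x'-y)\big).\tag{5}$$
Finally, if $U(r)=P_{s,r}u$ and $z_l=(r_l,x_l)$ with $s<r_2\le r_1\le s+1$, then
$$|U(z_1)-U(z_2)|\lesssim|z_1-z_2|^\alpha(r_2-s)^{-\alpha/2}\|u\|.\tag{6}$$

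Fix $\kappa=\min\{\alpha/10,(\sigma-\frac12)/20\}$, so that $5\kappa\le0.01$. Whenever we compare two cutoffs $\delta'\le\delta$, they may use different mollifiers.

**Lemma 5.** Let $Q_0(z,z')=\int p(z,\bar z)p(z',\bar z)\,d\bar z$. Let $\tilde Q$ be $Q_0$ or any covariance or cross-covariance of $X_\delta$ and $X_{\delta'}$. For $0\le\gamma\le\alpha$,
$$|\tilde Q(z,z')|\lesssim|z-z'|^{-1},\qquad|(\tilde Q-Q_0)(z,z')|\lesssim\delta^\gamma|z-z'|^{-1-\gamma},\tag{7}$$
$$|\tilde Q(z_1,z')-\tilde Q(z_2,z')|\lesssim|z_1-z_2|^\gamma\sum_{l=1,2}|z_l-z'|^{-1-\gamma}.\tag{8}$$
The norms of $X_\delta$ and $Y_\delta$ in $C([0,T];\mathcal C^{-\sigma})$, and $[X_\delta(0)]$, are at most $Z$. The same norms of the differences between the two cutoffs are at most $Z\delta^{\kappa/4}$.

*Proof.* The parabolic dimension is five, so
$$\int|z-\bar z|^{-3-\gamma}|z'-\bar z|^{-3}\,d\bar z\lesssim|z-z'|^{-1-\gamma}.$$
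Each mollified covariance is an average of $\int p(z,\bar z+e)p(z',\bar z)\,d\bar z$ over spatial shifts $e$. The density of $e$ is at most $Cb^{-3}1_{|e|\le2b}$ for some $b\le\delta$. Such an average of $|z-e|^{-1-\gamma}$ is $O(|z|^{-1-\gamma})$. Hence (3) and (4) give (7) and (8). The same argument applies to $Y$.

By (7) and (8), the $j$-th Littlewood–Paley block of $X_\delta$ or $Y_\delta$ has variance $O(2^j)$. Its time increments have variance $O(|t-t'|^{\kappa/2}2^{j(1+\kappa)})$, and its cutoff differences have variance $O(\delta^\kappa2^{j(1+\kappa)})$. Interpolation, Besov embedding and Kolmogorov's criterion give the claims in $\mathcal C^{-\sigma}$.

The variable $P_{0,t}X_\delta(0)(x)$ is the Wiener integral of the mollification of $p((t,x),\cdot)1_{s<0}$. By (3) and (4), its standard deviation is $O(t^{-1/4-\kappa/2})$ for $t\le1$. Increments in $x$ gain a factor $|x-x'|^\kappa$, and cutoff differences gain $\delta^\kappa$. Interpolate, apply Kolmogorov's criterion in $x$, and sum over $t=2^{-k}$ with weight $t^{\sigma/2}$. This suffices because $\|P_{0,t}X_\delta(0)\|$ decreases in $t$. ∎

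For fixed $\delta$, the mollified kernel is $O(\delta^{-3})$, and (4) gives $\|p(z,\cdot)-p(z',\cdot)\|_{L^1}\lesssim|z-z'|^\alpha$. Thus
$$\mathbb E|X_\delta(z)-X_\delta(z')|^2\lesssim\delta^{-3}|z-z'|^\alpha,\tag{9}$$
and likewise for $Y_\delta$. Both fields are therefore continuous.

## 3. The first two Picard terms

Fix $\delta>0$ and drop it from the notation. The function $v=\phi-X$ solves $\mathcal Lv=S(v)$, where $S=S_1+S_2$ and
$$S_1(v)=-\lambda\big((X+v)^3-3c_1(X+v)\big),\qquad S_2(v)=-18\lambda c_2(X+v).$$
On bounded time intervals, $S$ is a cubic polynomial with bounded coefficients and leading coefficient at most $-1/\Lambda$. Picard iteration and the maximum principle give a global order-preserving flow $\Phi_{s,t}$ of mild solutions on $C(\mathbb T^3)$.

For $I=[s,t]$ and $u\in C(\mathbb T^3;\mathbb C)$, put $U(r)=P_{s,r}u$ and
$$A_I(u)=\int_s^tP_{r,t}S_1(U(r))\,dr,$$
$$B_I(u)=\int_s^tP_{r,t}\big\{\partial_vS_1(U(r))\,A_{[s,r]}(u)+S_2(U(r))\big\}\,dr .$$
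Suppose $I$ is split into consecutive intervals $I_1,I_2$. We index the corresponding objects by $1,2$. Splitting the time integrals gives
$$\begin{aligned}A_I(u)&=P_2A_1(u)+A_2(P_1u),\\ B_I(u)&=P_2B_1(u)+B_2(P_1u)+DA_2(P_1u)A_1(u).\end{aligned}\tag{10}$$

Let $A_{I,m}$ ($m\le3$) and $B_{I,m}$ ($m\le5$) be the parts homogeneous of degree $m$ in $u$. Their norms are suprema over the complex unit ball. Clearly $\|A_{I,3}\|\le\Lambda|I|$ and $\|B_{I,5}\|\le3\Lambda^2|I|^2$.

**Proposition 6.** For each interval $I$ of length $h\le1$,
$$\|A_{I,m}\|\le Z\,h^{1-(3-m)/4-0.01},\qquad\|B_{I,m}\|\le Z\,h^{2-(5-m)/4-0.01}.$$
The differences between cutoffs $\delta'\le\delta$ satisfy the same bounds with an extra factor $\delta^{\kappa/2}$.

*Proof.*

**Step 1: reductions.** Evaluated at $x$, each polynomial is an integral against the outer kernel $p((t,x),z_1)$, where $z_1=(r_1,x_1)$. Replace this kernel by any deterministic function $k$ with
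$$|k(z_1)|\le(t-r_1)^{-\kappa}g_{t-r_1}(x-x_1).\tag{11}$$
It suffices to prove the moment bounds for the resulting scalar polynomials, uniformly in $x$ and $k$. Indeed, by (5), an increment of the outer kernel in $x$ is $C|x-x'|^\kappa$ times a sum of two functions of the form (11). The Banach-valued Kolmogorov criterion then controls the supremum over $x$. We absorb $\lambda(z_1)$ into $k$.

A scalar polynomial
$$\Theta(u)=\int\Theta(y)\,u(y_1)\cdots u(y_m)\,dy$$
has norm at most $\int|\Theta(y)|\,dy$. Our kernels lie in Wiener chaos of order at most five. By Minkowski's inequality and hypercontractivity, every $L^q(\Omega)$ norm of $\|\Theta\|$ is bounded by a constant times
$$\int\|\Theta(y)\|_{L^2(\Omega)}\,dy.\tag{12}$$

**Step 2: Wick expansion.** For $s<r_2<r_1<t$, write $z_l=(r_l,x_l)$ and
$$\tau_0=t-r_1,\qquad\tau_1=r_1-r_2,\qquad\tau_2=r_2-s .$$
We repeatedly use the Dirichlet integral
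$$\iint\tau_0^{-e_0}\tau_1^{-e_1}\tau_2^{-e_2}\,dr_1dr_2=Ch^{2-e_0-e_1-e_2}\qquad(e_0,e_1,e_2<1).\tag{13}$$

Put $V_l=X(z_l)+U(z_l)$ and $Q_{12}=Q(z_1,z_2)$. Wick products are taken with respect to $X$. The product formula reads
$$:\!V_1^2\!:\,:\!V_2^3\!:\;=\;:\!V_1^2V_2^3\!:+\,6Q_{12}:\!V_1V_2^2\!:+\,6Q_{12}^2V_2 .$$
The first two terms contribute to $B_I$ a linear combination of
$$\Theta(u)=\iint k(z_1)p(z_1,z_2)\lambda(z_2)\,Q_{12}^n:\!X(z_1)^iX(z_2)^j\!:U(z_1)^{m_1}U(z_2)^{m_2},\tag{14}$$
where $n\in\{0,1\}$, $i+m_1=2-n$ and $j+m_2=3-n$. The degree $m=m_1+m_2$ satisfies $i+j+2n=5-m$.

The last term combines with $S_2$ to give $18$ times
$$\iint k(z_1)\Sigma(z_1,z_2)(V_2-V_1)-\int k(z_1)\ell(z_1)V_1,\tag{15}$$
where
$$\Sigma(z_1,z_2)=p(z_1,z_2)\lambda(z_2)Q_{12}^2,\qquad\ell(z_1)=\int_{r_2<s}\Sigma(z_1,z_2)\,dz_2 .$$

**Step 3: the terms (14).** The kernel $\Theta(y)$ is obtained by replacing each factor $U(z_l)$ by a heat kernel $p(z_l,(s,y_b))$, with its own variable $y_b$.

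Take a Whitney decomposition of the time triangle into squares $W$. The side of each square is comparable to $\tau_*=\min_l\tau_l$, and small enough that each $\tau_l$ varies by a factor at most two on it. On a given square, let $\tau_l$ denote the maximal value. By (3), the product of the Gaussian in (11) and all the heat kernels is at most a constant times
$$\pi(x_1,x_2,y)=g_{\tau_0}(x-x_1)\,g_{\tau_1}(x_1-x_2)\prod_{b\le m_1}g_{\tau_1+\tau_2}(x_1-y_b)\prod_{b>m_1}g_{\tau_2}(x_2-y_b).$$
This is a probability density that does not depend on the point of $W$. Let $\pi(y)$ be its marginal. Let $\mathbf E_y$ denote expectation over two independent samples $(x_1,x_2)$ and $(x_1',x_2')$ of the conditional law given $y$.

Let $\Theta_W(y)$ be the contribution of $W$. It is a multiple Wiener integral. Since symmetrisation is a contraction in $L^2$, its second moment is bounded, up to a constant, by the single pairing $Q(z_1,z_1')^iQ(z_2,z_2')^j$. We use (7) in the weaker form
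$$|Q(z,z')|\lesssim|z-z'|^{-1-\kappa}\le|r-r'|^{-\kappa}|x-x'|^{-(1-\kappa)}.\tag{16}$$
Integrating the time singularities over $W\times W$ gives
$$\|\Theta_W(y)\|_{L^2}\lesssim|W|\,\tau_*^{-4\kappa}\tau_1^{-n/2}\,\pi(y)\,H(y)^{1/2},\tag{17}$$
$$H(y)=\mathbf E_y\Big[|x_1-x_1'|^{-i(1-\kappa)}|x_2-x_2'|^{-j(1-\kappa)}\Big].$$

To estimate $H$, lift $\pi$ to a Gaussian vector in Euclidean space and condition on the lifted $y$. A bound uniform in the lift gives the same bound on the torus. In each coordinate, the conditional inverse covariance of $(x_1,x_2)$ is
$$\frac1{C_0}\begin{pmatrix}d_1+\tau_1^{-1}&-\tau_1^{-1}\\-\tau_1^{-1}&d_2+\tau_1^{-1}\end{pmatrix},\qquad d_1=\frac1{\tau_0}+\frac{m_1}{\tau_1+\tau_2},\quad d_2=\frac{m_2}{\tau_2}.$$
Up to the factor $C_0^{-1}$, the marginal inverse variances are $d_1+d_2/(1+\tau_1d_2)$ and $d_2+d_1/(1+\tau_1d_1)$. Consequently, given $y$:

- $x_1$ has variance $\gtrsim\nu_1:=\tau_0\wedge(\tau_1+\tau_2)$;
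- given also $x_1$, the variable $x_2$ has variance $\gtrsim\nu_2:=\tau_1\wedge\tau_2$;
- both marginal variances are $\gtrsim\tau_0\wedge\tau_2$.

A periodised Gaussian of variance $\gtrsim\nu$, where $\nu\le1$, has density $O(\nu^{-3/2})$. For $0\le\gamma<3$, its distance to any point therefore has $(-\gamma)$-th moment $O(\nu^{-\gamma/2})$.

If $n=0$, integrate first in $x_2$ and then in $x_1$ to get $H\lesssim\nu_1^{-i/2}\nu_2^{-j/2}$.

If $n=1$, then $i+j\le3$. Bound the integrand of $H$ by $\sum_l|x_l-x_l'|^{-(i+j)(1-\kappa)}$ to get $H\lesssim(\tau_0\wedge\tau_2)^{-(i+j)/2}$.

Now integrate (17) in $y$ and sum over $W$. The quantity (12) is at most $C\iint\tau_*^{-4\kappa}b_n\,dr_1dr_2$, where
$$b_0=\nu_1^{-i/4}\nu_2^{-j/4},\qquad b_1=\tau_1^{-1/2}(\tau_0\wedge\tau_2)^{-(i+j)/4}.$$
Each $b_n$ is bounded by a sum of monomials $\tau_l^{-e}\tau_{l'}^{-e'}$ with $l\ne l'$, $e,e'\le\frac34$ and $e+e'=(5-m)/4$. For $b_0$, use $\nu_1\ge\tau_0\wedge\tau_2$ when $\nu_2=\tau_1$, and $\nu_1\ge\tau_0\wedge\tau_1$ when $\nu_2=\tau_2$. By (13), the result is $O(h^{2-(5-m)/4-4\kappa})$.

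**Step 4: the terms of $A_I$.** These are $\int k(z_1):\!X(z_1)^i\!:U(z_1)^m$ with $i=3-m$. Repeat Step 3 with one vertex, using Whitney intervals and $\tau_*=(t-r_1)\wedge(r_1-s)$. The conditional variance of $x_1$ is $\gtrsim\tau_*$. The resulting bound is
$$\int_I\tau_*^{-i/4-4\kappa}\,dr_1\lesssim h^{1-i/4-4\kappa}.$$

**Step 5: the term (15).** By (3) and (7),
$$|\Sigma|\lesssim\tau_1^{-1-\kappa}g_{\tau_1}(x_1-x_2),\qquad|\ell(z_1)|\lesssim(r_1-s)^{-\kappa}.\tag{18}$$
The part of (15) containing $U$ is deterministic and has degree one. By (6) and (13), its norm is at most a constant times
$$\iint\tau_0^{-\kappa}\tau_1^{-1-\kappa+\alpha/2}\tau_2^{-\alpha/2}+\int_I(t-r)^{-\kappa}(r-s)^{-\kappa}\,dr\lesssim h^{1-2\kappa}.$$

The part containing $X$ has degree zero. Step 4 with $i=1$ bounds $\int k\ell X$ by $Ch^{3/4-5\kappa}$ in $L^2(\Omega)$.

It remains to treat $\iint k\Sigma\,(X(z_2)-X(z_1))$. Let $\square Q$ be the covariance of $X(z_2)-X(z_1)$ and $X(z_2')-X(z_1')$. Apply (8) in each variable and take the geometric mean. Since distances are bounded, this gives
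$$|\square Q|\lesssim\big(|z_1-z_2||z_1'-z_2'|\big)^{(\alpha-\kappa)/2}\sum_{l,l'}|x_l-x'_{l'}|^{-1-\alpha}.\tag{19}$$
Fix $r_1,r_2$ and compute the variance of the spatial integral. Integrate first over $x_1$, keeping $x_1-x_2$ fixed, and then over the other variables. The standard deviation is at most
$$C\tau_0^{-\kappa-(1+\alpha)/4}\,\tau_1^{-1-\kappa+(\alpha-\kappa)/4}.$$
Since $\alpha>5\kappa$, Minkowski's inequality and (13) give $O(h^{3/4-9\kappa/4})$. These are the required bounds for $m=1$ and $m=0$.

**Step 6: differences.** The squared $L^2$ norm of a difference of two Wiener kernels is a sum of four integrals with signs $+,-,-,+$. They have the same form and differ only in their covariances. Replace each covariance by $Q_0$, one at a time. The four main terms cancel, and each error term contains a factor $\tilde Q-Q_0$.

By (7), this factor satisfies (16) with an extra $\delta^\kappa$. The same gain holds in (18). It also holds in (19), because (7) and (8) give
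$$|\square(\tilde Q-Q_0)|\lesssim\min\{\delta,|z_1-z_2|,|z_1'-z_2'|\}^\alpha\sum_{l,l'}|x_l-x'_{l'}|^{-1-\alpha}.$$
So every second moment above gains a factor $\delta^\kappa$, as does the deterministic term. ∎

## 4. Uniform estimates on the flow

Set $\rho_h=h^{-0.28}$. What matters about the exponent is that it lies between $\sigma/2$ and $2/7$. Note that
$$h\rho_h^2=h^{0.44},\qquad h\rho_h^3=h^{0.16},\qquad h^3\rho_h^7=h^{1.04}.$$
A step $h$ is always a negative power of two. A dyadic interval has the form $[kh,(k+1)h]\subset[0,T]$.

By Proposition 6, Markov's inequality and a union bound, there is a random step $h_*$ with $1/h_*\le Z$ such that every dyadic interval of length $h\le h_*$ satisfies
$$\|A_{I,m}\|\le h^{1.01}\rho_h^{3-m}\quad(m\le2),\qquad\|B_{I,m}\|\le h^2\rho_h^{5-m}\quad(m\le4).\tag{20}$$
Indeed, the probability of failure at step $h$ is $O(h^{-1+0.01q})$ for every $q$.

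We take $h_*$ below a sufficiently small constant and write $\rho_*=\rho_{h_*}$. The rest of this section is deterministic, and remains valid if $h_*$ is decreased.

**Lemma 7 (one step).** Let $I$ be dyadic with length $h\le h_*$. Then $\Phi_I$ extends holomorphically to the complex ball $\|u\|<\rho_h$. On this ball,
$$R_I:=\Phi_I-P_I-A_I-B_I\qquad\text{satisfies}\qquad\|R_I(u)\|\le Kh^{1.04},$$
where $K$ depends only on $\Lambda$.

*Proof.* Write $\rho=\rho_h$ and $\epsilon=h\rho^2$. The claimed bound is $K\rho\epsilon^3$. We argue by induction from small steps to large ones.

For sufficiently small $h$, depending on $\delta$ and the noise, we have $|X|\le\rho$, $c_1\le\rho^2$ and $c_2\le h\rho^4=h^{-0.12}$ on $[0,T]\times\mathbb T^3$. For complex $|v|\le4\rho$, it follows that
$$h|S_1(v)|\le C\rho\epsilon,\qquad h|S_2(v)|\le C\rho\epsilon^2.$$
Each derivative in $v$ costs a factor $C/\rho$. Picard iteration thus converges in the ball of radius $2\rho$, holomorphically in $u$. Successive substitution gives $v-U=O(\rho\epsilon)$, then $v-U-A=O(\rho\epsilon^2)$, then $\|R_I\|\le C_1\rho\epsilon^3$. The constant $C_1$ depends only on $\Lambda$.

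Now suppose the claim holds for the two halves of $I$. We may assume $K\epsilon\le1$. By (20), on the ball of radius $4\rho$ we have $A_l=O(\rho\epsilon)$ and $B_l=O(\rho\epsilon^2)$. Hence $u_1=\Phi_1(u)$ satisfies
$$\|u_1-P_1u\|\le C\rho\epsilon,\qquad\|u_1-P_1u-A_1(u)\|\le C\rho\epsilon^2,$$
with $C$ independent of $K$. In particular $\|u_1\|<\rho_{h/2}$, so $\Phi_2\circ\Phi_1$ is defined and holomorphic. By (10),
$$\begin{aligned}R_I(u)={}&P_2R_1(u)+R_2(u_1)+\big[B_2(u_1)-B_2(P_1u)\big]\\&+\big[A_2(u_1)-A_2(P_1u)-DA_2(P_1u)A_1(u)\big].\end{aligned}\tag{21}$$
By Taylor's formula and Cauchy's estimates, the two brackets together are at most $C_2\rho\epsilon^3$. Therefore
$$\|R_I(u)\|\le(2^{-0.04}K+C_2)h^{1.04}.$$
Choose $K=\max\{C_1,C_2/(1-2^{-0.04})\}$. ∎

From now on, balls consist of real functions.

**Lemma 8 (short times).** Let $h\le h_*$ and $0\le t-s\le h$. On the ball $\|u\|\le\rho_h/2$, the map $\Phi_{s,t}-P_{s,t}$ is bounded by $Ch^{0.16}$ and has Lipschitz constant at most $Ch^{0.44}$.

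*Proof.* For a dyadic interval of length $h$, this holds on the ball of radius $\frac34\rho_h$, by Lemma 7, (20) and Cauchy's estimate.

If $s,t$ are dyadic rationals, split $[s,t]$ into dyadic intervals of lengths $h_j$, using each length at most twice. The errors sum to $C\sum h_j^{0.16}\lesssim h^{0.16}$, so the orbit stays in the larger ball. The Lipschitz constant is at most $\prod(1+Ch_j^{0.44})-1\lesssim h^{0.44}$. General $s,t$ follow by continuity. ∎

**Lemma 9 (long times).** Let $0\le s\le t\le T$.

1. If $M\ge\rho_*$, then $\Phi_{s,t}$ maps the ball of radius $M$ into the ball of radius $3M$, with Lipschitz constant at most $\exp(CM^4)$.
2. For every $u$, $\|\Phi_{0,t}u\|\le C(t^{-1/2}+\rho_*)$.

*Proof.* Let $I=[s,t]$ be dyadic with length $h\le h_*$. Suppose $\|u\|\le b$, where $\rho_h/4\le b\le\rho_h/2$. We have
$$P_Iu+A_{I,3}(u)=\frac1h\int_IP_{r,t}\big(U-h\lambda U^3\big)(r)\,dr .$$
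Since $3\Lambda hb^2\le1$, the integrand has norm at most $b-hb^3/\Lambda$. By (20) and Lemma 7, the rest of $\Phi_I(u)$ is $O(h^{0.01}\,hb^3)$. Thus
$$\|\Phi_Iu\|\le b-\frac{hb^3}{2\Lambda}.\tag{22}$$

For part 1, choose $h$ with $4M\le\rho_h<5M$, and split $[s,t]$ at the multiples of $h$. By Lemma 8, the first piece ends in the ball of radius $\rho_h/3$. By (22), the full steps preserve this ball. The last piece stays in the ball of radius $\rho_h/2\le3M$. Each piece is $2$-Lipschitz, and there are at most $T/h+2\le CM^4$ pieces.

For part 2, suppose the norm is at most $\rho_h/2$ at some multiple of $h$. By (22), after a further time at most $C\rho_h^{-2}$ it is at most $\rho_h/4\le\rho_{2h}/2$, at a multiple of $2h$. Start from a step so small that the hypothesis holds at time zero, and sum the geometric series of waiting times. For each $h\le h_*$, it follows from (22) and Lemma 8 that $\|\Phi_{0,t}u\|\le\rho_h$ whenever $t\ge C\rho_h^{-2}$. Take the largest admissible $h$. ∎

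### The initial layer

Write $v(t)=P_{0,t}v_0+w(t)$, where $v_0=\varphi-X(0)$. This is the same $w$ as in §1.2. By Lemma 5, $[v_0]\le Z$. Since $\sigma/2\le0.27$, we can decrease $h_*$, keeping $1/h_*\le Z$, so that
$$[v_0]\,t^{-\sigma/2}+3\le\rho_t/8\qquad(0<t\le h_*).\tag{23}$$
Define
$$\mathcal G_s=\begin{cases}\{u:\|P_{s,t}u\|\le\rho_t/8\text{ for all }t\in(s,h_*]\},&s<h_*,\\ \{u:\|u\|\le5\rho_*\},&s\ge h_*.\end{cases}$$

**Lemma 10.** For $0\le s\le t\le T$, the map $\Phi_{s,t}$ is Lipschitz on $\mathcal G_s$ with constant $L=\exp(C\rho_*^4)$. Moreover,
$$\|w(t)\|\le Ct^{0.16}\le1\quad(t\le h_*),\qquad\|v(t)\|\le3\rho_*,\ \ \|w(t)\|\le4\rho_*\quad(t\ge h_*).\tag{24}$$

*Proof.* Let $u\in\mathcal G_s$ and $s<t\le h_*$. Split $[s,t]$ at the powers of two. If $s=0$, begin with a piece $[0,h_0]$ so short that $\|u\|\le\rho_{h_0}/2$.

Inductively, the solution starts each piece contained in $[h,2h]$ with norm at most $\rho_h/8+1\le\rho_h/2$. So Lemma 8 applies. Summing its bounds gives $\|\Phi_{s,t}u-P_{s,t}u\|\le Ct^{0.16}\le1$, which continues the induction. The product of the Lipschitz constants is bounded.

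At time $h_*$ the norm is at most $\rho_*$. Lemma 9(1) handles the later times, and also the case $s\ge h_*$. Finally, $v_0\in\mathcal G_0$ by (23), which gives (24). ∎

By (23), we also have
$$P_{0,s}v_0+e\in\mathcal G_s\qquad\text{if }\ \|e\|\le\begin{cases}3,&s<h_*,\\4\rho_*+2,&s\ge h_*.\end{cases}\tag{25}$$

### Telescoping

For any path $\tilde v$ and any partition $s=r_0<\dots<r_n=t$,
$$\tilde v(t)-\Phi_{s,t}\tilde v(s)=\sum_{k<n}\Big[\Phi_{r_{k+1},t}\big(\tilde v(r_{k+1})\big)-\Phi_{r_{k+1},t}\big(\Phi_{r_k,r_{k+1}}\tilde v(r_k)\big)\Big].\tag{26}$$
If $\mathcal L\tilde v=S(\tilde v)+f$ with $f$ bounded, Duhamel's formula gives
$$\tilde v(r')-\Phi_{r,r'}\tilde v(r)=\int_r^{r'}P_{\bar r,r'}f(\bar r)\,d\bar r+O(|r'-r|^2).\tag{27}$$
The constant in this error depends on $\delta$ and the noise. It plays no role once the mesh tends to zero.

## 5. Proof of Theorem 1

The claims about $Y_\delta$ are in Lemma 5, and (24) gives $\|w_\delta\|\le Z$. Part 3 is Lemma 9(2), applied on $[0,1]$ if $t\le1$ and on $[t-1,t]$ otherwise. Here we use that the class of media is invariant under time translations.

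### Comparison of two solutions

Consider one medium, cutoffs $\delta'\le\delta$, and data $\varphi,\varphi'$. Mark the second system by primes and use the smaller of the two values of $h_*$. Put
$$d=\delta^{\kappa/4}+[\varphi-\varphi'],$$
omitting the first term if the mollified noises coincide. By Lemma 5, $[v_0-v_0']\le Zd$.

Fix a deterministic step $h$. Proposition 6 gives
$$\sum_{|I|=h}\ \sup_{\|u\|\le\rho_h}\|(A_I+B_I-A_I'-B_I')(u)\|\le Zd/h.\tag{28}$$

Suppose first that $h\le2^{-10}h_*$. By (23) and (24), both solutions have norm at most $\rho_h/2$ on $[h,T]$, and
$$\|v(h)-v'(h)\|\le Zd/h+Ch^{0.16}.$$
Apply (26) to $\tilde v=v'$ on the grid $h,2h,\dots$. By Lemma 8, (24) and (25), all arguments lie in the appropriate sets $\mathcal G_s$. By Lemma 7 and (28), the one-step differences sum to at most $Ch^{0.04}+Zd/h$. Lemma 10 therefore gives
$$\max_{1\le k\le T/h}\|v(kh)-v'(kh)\|\le e^Z(h^{0.04}+d/h).\tag{29}$$
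Subtract the linear evolutions of the data. Use Lemma 8 between grid times and (24) on $[0,h]$. This gives
$$\|w-w'\|\le e^Z(h^{0.04}+d/h).$$
If $h>2^{-10}h_*$, the last inequality follows from (24) after enlarging $Z$.

Choose $h$ comparable to $\sqrt d\wedge1$. We obtain $\|w-w'\|\le e^Zd^{0.02}$. This proves part 2 and the Cauchy estimate for $w_\delta$.

### The flux

Let $\zeta$ solve
$$\mathcal L^*\zeta=-\nabla\cdot(a^{\mathsf T}\psi),\qquad\zeta(T)=0 .$$
By the energy and De Giorgi–Nash estimates [LSU, Ch. III], $\zeta$ is bounded in $L^2H^1$ and in a Hölder space, uniformly in the medium. Duality gives
$$J_\delta=\int\varphi\,\zeta(0)+\xi_\delta(\zeta1_{[0,T]})+\int_0^T\!\!\int\zeta\,S(v).\tag{30}$$
The first term does not depend on $\delta$. The second converges at rate $\delta$ in $L^2(\Omega)$, by the $H^1$ bound.

For the third term, set
$$F_I^\zeta(u)=\int_I\int\zeta\,S(\Phi_{s,r}u)\,dx\,dr .$$
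Define $A_I^\zeta$ and $B_I^\zeta$ by replacing the outer kernel in $A_I$ and $B_I$ by $\zeta(z_1)$. Since $\zeta(z_1)=\int\zeta(z_1)g_{t-r_1}(x-x_1)\,dx$, this is a bounded multiple of an average of kernels of the form (11). So Proposition 6 holds for these polynomials, and we include them in (20).

The remainder $R_I^\zeta=F_I^\zeta-A_I^\zeta-B_I^\zeta$ satisfies (21), with $P_2$ omitted and with a superscript $\zeta$ on $R_1,R_2,A_2,B_2$. The induction of Lemma 7 gives $|R_I^\zeta|\le Ch^{1.04}$. In particular, $|F_I^\zeta|\le Ch^{0.16}$.

Let $h\le2^{-10}h_*$. Splitting $[0,h]$ at the powers of two shows that it contributes $O(h^{0.16})$. Hence
$$\int_0^T\!\!\int\zeta S(v)=\sum_{1\le k<T/h}(A^\zeta+B^\zeta)_{[kh,(k+1)h]}\big(v(kh)\big)+O(h^{0.04}).$$
Taking $h=2^{-10}h_*$ bounds this by $Z$.

The polynomials in the sum have bounded Lipschitz constants on the relevant balls, and they satisfy (28). For two cutoffs with the same datum, we already know that $\|v(kh)-v'(kh)\|\le e^Z\delta^\theta/h$. The two integrals thus differ by at most $e^Z(h^{0.04}+\delta^\theta h^{-2})$. As before, this bound is trivial for $h>2^{-10}h_*$. Choose $h$ comparable to $\delta^{\theta/4}$.

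### Conclusion

After decreasing $\theta$, we have proved
$$\|\mathsf U_\delta-\mathsf U_{\delta'}\|_{\mathcal X}\le\min\{Z,e^Z\delta^\theta\}.$$
So $\mathsf U_\delta$ is Cauchy in every $L^q$, uniformly in the medium and the datum. The limit is independent of $\chi$ because different mollifiers were allowed.

A bound $\Xi\le e^Zb$ says that $\log_+(\Xi/b)$ has bounded moments. Such bounds, and bounds of the form $\Xi\le Z$, pass to the limit by Fatou's lemma. ∎

## 6. Homogenisation

### Two media at a fixed cutoff

Fix $\delta>0$ and two media, and use the smaller of their values of $h_*$. Write
$$Gf(t)=\int_0^tP_{r,t}f(r)\,dr,\qquad\mathsf c=3c_1-18c_2,\qquad F'=-(\phi')^3+\mathsf c'\phi' .$$
Then $w'=G'(\lambda'F')$. Put $\tilde w=G(\lambda F')$ and $\tilde v(t)=P_{0,t}v_0+\tilde w(t)$. With norms taken over $[0,T]\times\mathbb T^3$, define
$$D=\|P_{0,\cdot}\varphi-P'_{0,\cdot}\varphi'\|+\|Y-Y'\|+\|\mathsf c-\mathsf c'\|+\|\tilde w-w'\|,$$
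$$M=1+\|\phi'\|+\|\mathsf c'\|.$$

We have $\|X+\tilde v-\phi'\|\le D$. If $D\le1$, it follows that $\mathcal L\tilde v=S(\tilde v)+f$ with $\|f\|\le CM^2D$. By (24) for $w'$ and by (25), the unit ball around $\tilde v(s)$ lies in $\mathcal G_s$. Apply (26), (27) and Lemma 10, and let the mesh tend to zero. This gives $\|\tilde w-w\|\le LT\|f\|$. Hence
$$\|w-w'\|\le e^ZM^2D.\tag{31}$$
If $D>1$, then (31) follows from (24).

We now bound $M$ and $D$. The mollified kernels are $O(\delta^{-3})$ in $L^\infty$ and at most $1$ in $L^1$. So $|Q|\lesssim\delta^{-3}$. Together with (9) and (24), this gives $M\le Z\delta^{-C}$.

The squared $L^2$ distance between the two mollified kernels at $z$ is at most $C\delta^{-3}e^{|t|/2}\eta$. Therefore
$$|(Q-Q')(z,\bar z)|\lesssim\delta^{-3}\eta^{1/2}e^{(|t|+|s|)/4}.$$
The growth in $s$ is integrable against (3). Interpolation with (9) and Kolmogorov's criterion also give $\|Y-Y'\|\le Z\delta^{-C}\eta^{1/4}$. Changing one factor at a time in $c_2$ and in $\tilde w$, we obtain
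$$D\le Z\delta^{-C}\eta^{1/4}+C\mathcal R,\tag{32}$$
where
$$\mathcal R=\|G'((\lambda-\lambda')F')\|+\sup_{0\le t\le T,\,x}\Big|\int p'(z,\bar z)(\lambda-\lambda')(\bar z)Q'(z,\bar z)^2\,d\bar z\Big| .$$

### Proof of Theorem 2

If $\lambda=\lambda'$, then $\mathcal R=0$. By Theorem 1, (31) and (32), the renormalised solutions differ by at most $e^Z(\delta^\theta+\delta^{-C}\eta^{1/4})$ for each $\delta$. Taking $\delta$ to be a small power of $\eta\wedge1$ proves the quantitative statement.

Now let $\mathbf a_n\to\mathbf a$. We first show that $\eta_n\to0$. By (3) and (4), the maps $z\mapsto p_n(z,\cdot)\in L^1$ are equicontinuous. For fixed $z$ their values are precompact in $L^1$, by the Kolmogorov–Riesz criterion. H-convergence identifies every subsequential limit as $p$. So the convergence is locally uniform in $z$, which handles the first term of $\eta_n$. The functions $P^n_{0,t}\varphi_n$ are equicontinuous on $[0,T]\times\mathbb T^3$, by (3) and (6). They converge weakly, and hence uniformly, which handles the second term.

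Fix $\delta>0$ and let the primed medium be the limit. In $\mathcal R$, the bounded weak-$*$ null sequence $\lambda_n-\lambda$ is tested against a compact subset of $L^1$ that does not depend on $n$. Thus $\mathcal R\to0$ almost surely. By (31) and (32), $Y_\delta^n$, $w_\delta^n$, $\phi_\delta^n$ and $\mathsf c^n$ converge uniformly, in probability.

For the flux, let $\zeta_n$ be the dual solutions from §5. For $f\in L^2$,
$$\iint\zeta_nf=\iint a_n\nabla G_nf\cdot\psi\longrightarrow\iint\zeta f$$
by H-convergence. The uniform Hölder bound shows that $\zeta_n\to\zeta$ uniformly. All three terms of (30) therefore converge in probability. In the last one, $\lambda_n$ is integrated against a uniformly convergent sequence.

We have shown that $\mathsf U_\delta^{\mathbf a_n}\to\mathsf U_\delta^{\mathbf a}$ in probability for each $\delta>0$. The uniform moment bounds give convergence in $L^q$. Finally, write
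$$\mathsf U^{\mathbf a_n}_{\delta_n}-\mathsf U^{\mathbf a}=(\mathsf U^{\mathbf a_n}_{\delta_n}-\mathsf U^{\mathbf a_n}_\delta)+(\mathsf U^{\mathbf a_n}_\delta-\mathsf U^{\mathbf a}_\delta)+(\mathsf U^{\mathbf a}_\delta-\mathsf U^{\mathbf a}).$$
Let $n\to\infty$ and then $\delta\to0$, using the uniformity in Theorem 1. ∎

### Proof of Corollary 3

The classical homogenisation theorem [ZKO2] states that, almost surely, $a(t/\varepsilon^2,x/\varepsilon)$ H-converges on every bounded cylinder to a constant deterministic matrix $\bar a$. H-convergence is sequentially compact, local, and independent of boundary conditions [ZKO1]. The periodised fields therefore H-converge to $\bar a$ on the torus. By the ergodic theorem, $\lambda_\varepsilon\to\mathbb E\lambda$ weak-$*$ almost surely. Apply Theorem 2 to each such realisation. ∎

## 7. Proof of Theorem 4

The medium is now time-independent. Write $P_t=P_{0,t}$, with kernel $p_t(x,y)$.

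**Step 1: rough data.** For $t\le1$, apply Caccioppoli's inequality on cubes of side comparable to $\sqrt t$, and sum using (3). This gives
$$\sup_x\int_{t/4}^{t/2}\|\nabla_yp_r(x,\cdot)\|_{L^1}\,dr\lesssim t^{1/2}.$$
We have $P_t=\frac4t\int_{t/4}^{t/2}P_{t-r}P_r\,dr$, and $p_{t-r}\lesssim g_t$ in this range. It follows that $\|P_t\nabla\cdot f\|\lesssim t^{-1/2}\|f\|$.

For $j\ge0$, the Littlewood–Paley block $\Delta_j\varphi$ is the divergence of a field of size $O(2^{-j}\|\Delta_j\varphi\|)$. Hence
$$\|P_t\varphi\|\lesssim\sum_{j\ge-1}\min\{1,2^{-j}t^{-1/2}\}\,2^{j\sigma}\|\varphi\|_{-\sigma}\lesssim t^{-\sigma/2}\|\varphi\|_{-\sigma}.$$
So $[\varphi]\lesssim\|\varphi\|_{-\sigma}$. By Theorem 1(2), the solution extends continuously to data in $\mathcal C^{-\sigma}$, uniformly in the medium and in $\delta$. By density, Theorem 2 then gives convergence of solutions on $[t_0,T]$ for data converging in $\mathcal C^{-\sigma}$.

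For bounded Lipschitz $F$, the functions $\varphi\mapsto\mathbb EF(\phi_\delta(t;\varphi))$ converge uniformly on bounded sets to a continuous function. The Markov property of (1) therefore passes to the limit, and the limit is Feller.

**Step 2: a constant force reverses any order.** Fix $\delta>0$, take $T=1$, and use the value of $h_*$ from (20), which does not depend on the datum. Choose a deterministic step $h_1$ such that $\mathcal E=\{h_*\ge h_1\}$ has probability at least $\frac12$.

By Lemma 9(2), there is a deterministic step $h\le h_1\wedge\frac12$ such that, on $\mathcal E$,
$$\|\Phi_{0,t}u\|\le\rho_h/40\qquad\text{for all }u\text{ and all }t\in[\tfrac12,1].$$
Neither $h_1$ nor $h$ depends on $\delta$ or on the medium.

Add to the noise the spatially constant force
$$f=\frac{\rho_h}{5h}1_{[1-h,1]}(t).$$
Keeping the original $X$, the forced solution is $X+\tilde v$, where $\mathcal L\tilde v=S(\tilde v)+f$. As long as $\|\tilde v\|<\rho_h/2$, Lemma 8 with (26) and (27) gives the pointwise estimate
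$$\tilde v(t)-v(t)=\frac{\rho_h}{5h}(t-1+h)\big(1+O(h^{0.44})\big),\qquad t\in[1-h,1].$$
The last factor lies in $[\frac12,\frac32]$. Thus $\|\tilde v\|\le\rho_h/40+3\rho_h/10<\rho_h/2$, and by continuity the estimate holds up to time $1$. It gives $\tilde v(1)\ge\rho_h/10-\rho_h/40>\rho_h/40$. Therefore, on $\mathcal E$,
$$\phi_\delta(1;\varphi,\xi+f)\ge\phi_\delta(1;\varphi',\xi)\qquad\text{for all continuous }\varphi,\varphi'.\tag{33}$$

**Step 3: synchronisation.** Put
$$\mathsf m=1_{\mathcal E}\min\big\{1,\exp\big(-\xi(f)-\tfrac12\|f\|_{L^2}^2\big)\big\}.$$
The exponential has a fixed law and $\mathbb P(\mathcal E)\ge\frac12$. So $\mathbb E\mathsf m\ge\epsilon_0>0$, uniformly in $\delta$ and the medium.

Let $F:C(\mathbb T^3)\to[0,1]$ be measurable and increasing. The Cameron–Martin formula and (33) give
$$\mathbb EF(\phi_\delta(1;\varphi))\ge\mathbb E\big[\mathsf mF(\phi_\delta(1;\varphi'))\big]\ge\mathbb EF(\phi_\delta(1;\varphi'))-(1-\epsilon_0).$$
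The Markov semigroup preserves increasing functions, so it reduces their oscillation by a factor $1-\epsilon_0$ in each unit of time.

For ordered data $\varphi\ge\varphi'$,
$$\mathbb E\|\phi_\delta(t)-\phi'_\delta(t)\|_{L^1}=\int_{\mathbb R}\Big[\mathbb P\Big(\int\phi_\delta(t)>r\Big)-\mathbb P\Big(\int\phi_\delta'(t)>r\Big)\Big]dr .$$
The integrand is at most $(1-\epsilon_0)^{\lfloor t\rfloor}$. For $t\ge1$ it is also at most $Cr^{-2}$, by Theorem 1(3). Hence the integral is at most $Ce^{-ct}$. For general data, both solutions lie between those started from $\varphi\wedge\varphi'$ and $\varphi\vee\varphi'$, so the same bound holds.

By Theorem 1(3), the supremum norm of the difference has bounded moments. The inequality
$$\|u\|_{-\sigma}\lesssim\|u\|_{L^6}\le\|u\|_{L^1}^{1/6}\|u\|^{5/6}$$
now gives (2) for $\delta>0$ and continuous data. Let $\delta\to0$ and use density.

**Step 4: conclusion.** For $t\ge T\ge1$, let $\phi^{[T]}(t)$ be the solution started from zero at time $t-T$, with the same noise. Condition on the past at time $t-T$ and use (2), first for $\delta>0$ and then in the limit. This gives
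$$\mathbb E\|\phi(t;\varphi)-\phi^{[T]}(t)\|_{-\sigma}\le Ce^{-cT},$$
with $C,c$ independent of $T$, the datum and the medium.

The law of $\phi^{[T]}(t)$ depends on neither $t$ nor $\varphi$. So the laws of $\phi(t;\varphi)$ converge in $W_1$ to a measure $\mu_{\mathbf a}$, uniformly in $\varphi$ and $\mathbf a$. This measure is invariant by the Feller property. It is the only invariant measure because it attracts every initial law.

If $\mathbf a_n\to\mathbf a$, time translation gives
$$\sup_{t\ge T}\mathbb E\|\phi^{\mathbf a_n}(t)-\phi^{\mathbf a}(t)\|_{-\sigma}\le2Ce^{-cT}+\mathbb E\|\phi^{\mathbf a_n}(T;0)-\phi^{\mathbf a}(T;0)\|_{-\sigma}.$$
The last term tends to zero by Theorem 2, and Step 1 covers $[t_0,T]$. Letting $n\to\infty$ and then $T\to\infty$ proves convergence uniformly in time. The same supremum bounds $W_1(\mu_{\mathbf a_n},\mu_{\mathbf a})$, which therefore tends to zero. ∎
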